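# Asymptotic stability of the Gross–Pitaevskii vortex in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree-one vortex of the planar Gross–Pitaevskii equation is asymptotically stable modulo translations and phase shifts. The perturbation is only assumed to be small in the energy space. No symmetry, localization or additional regularity is required. We also prove an integrated local energy decay estimate for the nonlinear flow, and show that the modulation cannot be omitted. This answers two questions of Gravejat, Pacherie and Smets.

## 1. Introduction

The Gross–Pitaevskii equation
$$i\Psi_t+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad (t,x)\in\mathbb R\times\mathbb R^2,\tag{GP}$$
has the smooth stationary solution $V=f(r)e^{i\theta}$, the degree-one vortex. Its profile satisfies $f(0)=0$ and $f'>0$ on $[0,\infty)$. At infinity, $f'\sim r^{-3}$ and $\partial_r^j(1-f^2)=O(r^{-2-j})$; see [HH, GPS, CGP].

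Following [GPS], let $H$ be the Hilbert space with norm
$$\|\Psi\|_H^2=\int|\nabla(\Psi V^*)|^2+(1-|V|^2)|\nabla\Psi|^2,$$
where $*$ denotes complex conjugation. It embeds in $H^1_{\rm loc}\cap L^2(\langle x\rangle^{-6}dx)$. The energy space is $E=\{\Psi\in H:1-|\Psi|^2\in L^2\}$, with distance
$$d_E(\Psi_1,\Psi_2)=\|\Psi_1-\Psi_2\|_H+\big\||\Psi_1|^2-|\Psi_2|^2\big\|_{L^2}.$$

Write $\langle z,z'\rangle=\operatorname{Re}(z^*z')$ and $\mathcal Z=\operatorname{span}_{\mathbb R}\{iV,\partial_1V,\partial_2V\}$. Fix a smooth radial nonincreasing cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_R=\chi(\cdot/R)$ and $\psi_R=\chi_R-\chi_{R/2}$.

We use the following orbital stability theorem.

**Theorem A** ([GPS, Theorem 2 and Propositions 3, 4, 7]). *Let $\Psi_0\in E$ and $d_E(\Psi_0,V)\le\delta$, with $\delta$ small. Then (GP) has a unique solution $\Psi\in C(\mathbb R;\Psi_0+H^1)$ with datum $\Psi_0$. There are $C^1$ functions $a(t)\in\mathbb R^2$ and $\varphi(t)\in\mathbb R$ such that*
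$$\varepsilon(t)=e^{-i\varphi(t)}\Psi(t,\cdot+a(t))-V$$
*satisfies $d_E(V+\varepsilon(t),V)\le C\delta$ and*
$$\int\chi\langle\varepsilon(t),Z\rangle=0\qquad(Z\in\mathcal Z).\tag{1.1}$$
*Moreover, $|a(t)|+|e^{i\varphi(t)}-1|\le C\|\Psi(t)-V\|_H$ whenever the right side is small.*

### Previous results

Theorem A is the strongest nonlinear result I know of for this problem. Its authors ask whether $V$, or at least its orbit, is asymptotically stable. They also ask whether $V$ is stable without modulation. Asymptotic stability is still recorded as unresolved in [dPJMW] (September 2026).

Linear stability and nondegeneracy are due to Weinstein–Xin [WX] and del Pino–Felmer–Kowalczyk [dPFK]. Collot–Germain–Pacherie [CGP] and Lührmann–Schlag–Shahshahani [LSS] analyse the *linearized* flow for *equivariant* perturbations. In that class, [CGP] proves dispersive estimates, excludes embedded eigenvalues, and announces work on the nonlinear problem.

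For related models, asymptotic stability is known for the one-dimensional black soliton [GS]. It is also known for equivariant, localized perturbations of the self-dual abelian Higgs vortex [LPPSS].

### New results

**Theorem 1.** *There are $\delta_0,C>0$ such that, if $\Psi_0\in E$ and $d_E(\Psi_0,V)\le\delta\le\delta_0$, then*
$$\int_{\mathbb R}\Big(\|\varepsilon\|_{H^1(B_2)}^2+|\dot a|^2+\dot\varphi^2\Big)dt\le C\delta^2$$
*and*
$$\sup_{R\ge2}\frac1R\int_{\mathbb R}\int_{2<|x|<R}\Big(|\nabla(\varepsilon/V)|^2+\big(|V+\varepsilon|^2-|V|^2\big)^2\Big)dx\,dt\le C\delta^2.$$
*As $t\to\pm\infty$, we have $\dot a(t)\to0$, $\dot\varphi(t)\to0$, and*
$$e^{-i\varphi(t)}\Psi(t,\cdot+a(t))\longrightarrow V$$
*weakly in $H$ and strongly in $H^s_{\rm loc}$ for every $s<1$.*

Convergence in $d_E$ is ruled out by conservation of the renormalized energy, unless $\Psi_0$ lies on the orbit of $V$. We do not claim that $a$ and $\varphi$ converge. The next result shows that modulation is necessary.

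**Theorem 2.** *There is $c_*>0$ such that every neighbourhood of $V$ in $E$ contains a datum whose solution satisfies $\sup_t d_E(\Psi(t),V)\ge c_*$.*

Along the way we exclude embedded eigenvalues of the linearized operator in every angular harmonic (Proposition 7.1).

### Method

The scheme resembles the inner–outer argument that Dávila and Van Steirteghem [DV], building on [DdPW], use to prove stability of the degree-one harmonic map under the heat flow. As there, the soliton has zero modes decaying only like $1/|x|$. Their tails are treated as sources for a constant-coefficient outer problem. Modulation removes the zero modes from the inner problem, and the coupling gains a power of the gluing radius. The radial outer mode needs a nonlocal correction, the function $\zeta$ of Section 4.

The heat kernel bounds of [DV] have no counterpart here, because (GP) has travelling waves of arbitrarily small energy [BGS]. We use a Morawetz identity instead, in the spirit of the virial method of [KMM]. Its cubic terms have no sign, and estimating them directly loses a fixed amount at each dyadic scale.

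The main new step removes this loss. The time-integrated stress tensor is almost divergence free, so it is close to the cofactor matrix of a Hessian. An Alexandrov–Bakelman–Pucci argument then shows that negative stress concentrated on a small set, such as the track of a travelling wave, is negligible. Related compensation phenomena appear in [Se, GRS].

## 2. Notation

Implicit constants are absolute, and $\delta$ is small. The perturbation solves
$$i\varepsilon_t=\mathcal L\varepsilon+\dot\varphi V+i\dot a\cdot\nabla V+\mathcal N,\tag{2.1}$$
where
$$\begin{aligned}\mathcal L\varepsilon&=-\Delta\varepsilon-(1-f^2)\varepsilon+2\langle V,\varepsilon\rangle V,\\ \mathcal N&=\dot\varphi\varepsilon+i\dot a\cdot\nabla\varepsilon+|\varepsilon|^2V+(2\langle V,\varepsilon\rangle+|\varepsilon|^2)\varepsilon.\end{aligned}$$
Differentiate (1.1). Since $\int\chi\langle Z,Z'\rangle$ is positive definite on $\mathcal Z$, we obtain
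$$|\dot a|+|\dot\varphi|\lesssim\|\varepsilon\|_{L^2(B_2)},\qquad \|\mathcal N\|_{L^2(B_R)}\le C_R\delta\|\varepsilon\|_{H^1(B_R)}\quad(R\ge2).\tag{2.2}$$

Let $\kappa=(1-\chi)/V$. Define the outer field and the energy density by
$$u=e^{i\varphi}(1+\kappa\varepsilon),\qquad\eta=|u|^2-1,\qquad \mathsf e=|\nabla u|^2+\eta^2+1_{B_2}(|\varepsilon|^2+|\nabla\varepsilon|^2).$$
Theorem A gives $\int\mathsf e\,dx\lesssim\delta^2$ for all $t$. We use four control functions:
$$h^2=e^{-|\cdot|}*\mathsf e,\qquad m(t)^2=\int\langle x\rangle^{-3/2}\mathsf e\,dx,\qquad k=\frac{h+m}{\langle x\rangle}+mh,$$
$$g(t,x)=\sup_y e^{-|x-y|}\min_{|c|=1}\|u(t)-c\|_{L^4(B_3(y))}.$$
Thus $h$ measures local energy, $g$ measures local amplitude, and $k$ will bound the errors caused by the vortex.

By Poincaré's inequality, for each $(t,y)$ there is $c$ with $|c|=1$ and $\|u-c\|_{H^1(B_6(y))}\lesssim h(t,y)$. Also $h(t,x)\le e^{|x-y|/2}h(t,y)$. We have
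$$g\lesssim h\lesssim\delta,\qquad \int h^2dx\lesssim\delta^2,\qquad |\dot a|+|\dot\varphi|\lesssim m\lesssim\delta,\qquad h\lesssim\langle x\rangle^{3/4}m.$$
Each of $g,h,k$ varies by at most a bounded factor on unit balls.

We write $F=O_q(\mathfrak a)$ if $\|F(t)\|_{L^q(B_1(x))}\lesssim\mathfrak a(t,x)$ for all $t,x$. By Fubini's theorem, $|F|^q$ may then be replaced by $\mathfrak a^q$ in upper bounds for integrals over balls of radius at least $1$, or against weights that vary boundedly on unit balls.

Fix $T\ge1$. **An overline denotes integration over $-T\le t\le T$.** Put $[F]=F(T)-F(-T)$ and $h_T^2=h(T)^2+h(-T)^2$. Define
$$I_y(\lambda)=\frac1\lambda\int_{B_\lambda(y)}\overline{h^2},\qquad \tilde I_y(\lambda)=\frac1\lambda\int_{B_\lambda(y)}\overline{k^2},\qquad X=\delta^2+\sup_{\lambda\ge1}I_0(\lambda).$$
The quantity $X$ is finite and continuous in $T$, and $X\lesssim\delta^2$ when $T=1$. Dyadic summation gives
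$$\overline{m^2}\lesssim X,\qquad\int_{B_\lambda}\overline{k^2}\lesssim X\log(2\lambda).\tag{2.3}$$

We assume $X\le1$ and prove $X\lesssim\delta^2$. By continuity, this bound then holds for every $T$.

## 3. The outer equations

For $|x|\ge2$ we have $u=\Psi(t,x+a)/V$. Let
$$b_0=(1-\chi)\frac{x^\perp}{|x|^2},\qquad b=\dot a-2b_0,\qquad\beta=-\dot a\cdot b_0.$$
Then $\operatorname{div}b=0$ and
$$iu_t+\Delta u=\eta u+ib\cdot\nabla u+\beta u+G.\tag{3.1}$$
Outside $B_2$,
$$G=(f^2-1)\eta u+i(\dot a\cdot\nabla\log f)u-2\nabla\log f\cdot\nabla u.$$
Inside, (2.1) and (2.2) give $\|G\|_{L^2(B_2)}\lesssim m$. Hence
$$G=O_2\big(\langle x\rangle^{-2}(h+m)\big),\qquad\langle iu,G\rangle=O_1\big(\langle x\rangle^{-3}(h+m)\big).\tag{3.2}$$

For a real pair $w=(n,\Theta)$, write $\partial w=(n,\nabla n,\nabla\Theta)$ and
$$\Lambda(w)=2n^2+|\nabla n|^2-|\nabla\Theta|^2,\qquad S(w)=2\nabla w\otimes\nabla w+\Lambda(w)\,\mathrm{Id}.$$
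Here $\nabla w\otimes\nabla w=\nabla n\otimes\nabla n+\nabla\Theta\otimes\nabla\Theta$.

**Lemma 3.1.** *There is $w=(n,\Theta)\in C(\mathbb R;H^1_{\rm loc})$ such that*
$$\partial w=O_2(h),\qquad h^2\lesssim e^{-|\cdot|}*|\partial w|^2+e^{-|x|}m^2,\tag{3.3}$$
$$n_t+\Delta\Theta=\operatorname{div}P,\qquad\Theta_t+2n-\Delta n=Q,\qquad P,Q=O_2(gh+k).\tag{3.4}$$
*There is also a momentum law*
$$\mathbf p_t+\operatorname{div}\big(S(w)+S_1+S_2\big)=F+\nabla\Delta F_0,\tag{3.5}$$
*in which $S_1$ is symmetric and*
$$\mathbf p,F_0=O_1(h^2),\quad S_1=O_1(gh^2+hk),\quad S_2=O_1(hk),\quad F=O_1(\langle x\rangle^{-1}hk).$$

*Proof.* Since $u$ may vanish, we lift a regularization of it, as in Gérard's description of the energy space [Ge]. Let $\Gamma$ be a radial mollifier supported in $B_1$. Then $|\Gamma*u|=1+O(\delta)$, so $\Gamma*u=|\Gamma*u|e^{i\phi}$ with $\phi$ continuous on $\mathbb R\times\mathbb R^2$. Write
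$$u=e^{i\phi}(1+z),\qquad z=z_1+iz_2.$$
The definition of $g$, Sobolev's inequality and (3.1) give
$$z=O_4(g),\quad\nabla\phi,\nabla^2\phi=O_\infty(g),\quad \nabla z=O_2(h),\quad\phi_t=O_\infty(h+k),$$
and $z,\eta=O_q(h)$ for every finite $q$. Set
$$n=z_1+\tfrac12\Gamma*|z|^2,\qquad\Theta=\phi+z_2.$$
Then
$$\eta=2n+O_2(gh),\qquad e^{-i\phi}\nabla u=\nabla n+i\nabla\Theta+O_2(gh).\tag{3.6}$$
This gives (3.3), with an additional term $e^{-|\cdot|}*h^4$ on the right. That term is at most $h^2\int h^2\lesssim\delta^2h^2$ and can be absorbed.

*The system.* Substitution in (3.1) gives $(i\partial_t+\Delta)(z_1+i\Theta)-2z_1=\mathcal R_1+i\mathcal R_2$, where
$$\begin{aligned}\mathcal R_1+i\mathcal R_2={}&|z|^2+\eta z+(\phi_t-i\Delta\phi)z-2i\nabla\phi\cdot\nabla z+|\nabla\phi|^2(1+z)\\&+e^{-i\phi}(ib\cdot\nabla u+\beta u+G)=O_2(gh+k).\end{aligned}$$
The real part is the second equation of (3.4), with $Q=-\mathcal R_1+(1-\frac12\Delta)\Gamma*|z|^2$. The imaginary part is $\partial_tz_1+\Delta\Theta=\mathcal R_2$.

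Pairing (3.1) with $iu$ gives
$$\tfrac12\eta_t+\Delta\Theta=\operatorname{div}P'+\langle iu,G\rangle,\qquad P'=-\eta\nabla\phi-\langle iz,\nabla z\rangle+\tfrac12b\eta=O_1(gh+k).$$
Let $\Gamma_1$ be the smooth radial vector field with divergence $\Gamma$, and let $\Gamma_2=x/(2\pi|x|^2)-\Gamma_1$. Then $|\Gamma_1|\lesssim\langle x\rangle^{-1}$, while $\Gamma_2$ is integrable and supported in $B_1$. Since $n=z_1-\Gamma*z_1+\frac12\Gamma*\eta$, the first equation of (3.4) holds with
$$P=\Gamma_2*\mathcal R_2+\Gamma*P'+\Gamma_1*\langle iu,G\rangle.$$
By (3.2), the last term is bounded by $Cm\int\langle x-y\rangle^{-1}\langle y\rangle^{-9/4}dy\lesssim m/\langle x\rangle\le k$.

*The momentum law.* For $\alpha=0,1,2$, with $\partial_0=\partial_t$, put $p_\alpha=\eta\partial_\alpha\phi+2z_1\partial_\alpha z_2$. Let $\mathbf p=(p_1,p_2)$. Since $\langle iu,\partial_\alpha u\rangle=p_\alpha+\partial_\alpha(\Theta-z_1z_2)$, we have
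$$2\langle i\partial_\alpha u,\partial_ju\rangle=\partial_\alpha p_j-\partial_jp_\alpha.$$
Pairing (3.1) with $2\partial_ju$ therefore gives
$$\begin{aligned}&\partial_tp_j+2\partial_l\langle\partial_lu,\partial_ju\rangle-\partial_j\big(|\nabla u|^2+\tfrac12\eta^2+p_0\big)\\&\qquad=\partial_l(b_lp_j)+\partial_j(\beta\eta-b\cdot\mathbf p)+\big(p_l\partial_jb_l-\eta\partial_j\beta+2\langle G,\partial_ju\rangle\big).\end{aligned}$$
The first two terms on the right define $-\operatorname{div}S_2$, and the last defines $F$. Moreover,
$$p_0=2z_1\Theta_t+|z|^2\phi_t=\Delta(z_1^2)-2|\nabla z_1|^2-4z_1^2-2z_1\mathcal R_1+|z|^2\phi_t.$$
With (3.6), this proves (3.5), where $F_0=z_1^2$.

To justify these computations, keep $\phi,b,\beta$ fixed, mollify $u$ in $x$, and define $G$ by (3.1). The mollified $u$, $\nabla u$ and $G$ converge in $L^2_{\rm loc}$, and $u$ stays bounded in $L^\infty_tH^1_{\rm loc}$. The final identities thus pass to the limit in distributions. ∎

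Put
$$D=nQ-P\cdot\nabla\Theta,\qquad\mathcal C=S_1+D\,\mathrm{Id}.$$
Both are $O_1(gh^2+hk)$. System (3.4) implies the equipartition identity
$$\Lambda(w)-D=\tfrac12\Delta(n^2-\Theta^2)+\operatorname{div}(\Theta P)-\partial_t(n\Theta).\tag{3.7}$$

**Lemma 3.2.** *For every $x$, $\ \sup_{|t|\le T}g(t,x)^4\lesssim\overline{h^2}(x)+\overline{k^2}(x)$.*

*Proof.* Fix $y$, let $\tilde\chi=\chi_3(\cdot-y)$, and put $M(t)=\min_{|c|=1}\int\tilde\chi^2|u-c|^2$. Then $M\lesssim h(t,y)^2$. The minimizer $c(t)$ is the normalized weighted mean of $u$, and $\|u-c\|_{H^1(B_6(y))}\lesssim h$.

By (3.1), $\|u_t\|_{H^{-1}(B_6(y))}\lesssim h+k$. Hence
$$|M'|=2\Big|\int\langle u_t,\tilde\chi^2(u-c)\rangle\Big|\lesssim h(h+k).$$
Since $T\ge1$, it follows that $\sup_{|t|\le T}M\lesssim\overline{h^2}(y)+\overline{k^2}(y)$. Ladyzhenskaya's inequality gives $\|u-c\|_{L^4(B_3(y))}^4\lesssim M$. Multiply by $e^{-4|x-y|}$ and take the supremum over $y$. ∎

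## 4. A Morawetz inequality

Let $1\le\rho\le L$ be dyadic, and suppose that $y=0$ or $|y|\ge8L$. In this section, polar coordinates, $x^\perp$ and $\chi_L$ are centred at $y$. Put $s=(r^2+\rho^2)^{1/2}$.

Write $w=w^0+w^\perp$, where $w^0$ is the mean over circles, and define
$$\mathcal T=s^{-3}\,\overline{\Big(2|\partial_\theta w|^2-\tfrac12|\Theta^\perp|^2+\mathcal C(x^\perp,x^\perp)\Big)}.$$
If $\psi$ is radial and $0\le\psi\le1_{B_\lambda(y)}$, Wirtinger's inequality gives the crude bound
$$\int\psi\,\mathcal T\ge-C\int_{B_{\lambda+1}(y)}s^{-1}\,\overline{(\delta h^2+hk)}.\tag{4.1}$$

**Lemma 4.1.** *We have*
$$\int\chi_L\Big(\frac{\rho^2}{s^3}\overline{|\partial w|^2}+\mathcal T\Big)\le C\,\mathrm{Err},$$
*where, with a sum over dyadic $\lambda$,*
$$\mathrm{Err}=I_y(4L)+\int_{B_{4L}(y)}h_T^2+\sum_{\rho\le\lambda\le4L}\Big\{\Big(\lambda^{-1/2}+\delta\frac{\rho^2}{\lambda^2}\Big)I_y(\lambda)+\sqrt{I_y(\lambda)\tilde I_y(\lambda)}\Big\}.$$

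*Proof.* We repeatedly use $s^{-j}1_{B_{4L}(y)}\lesssim\sum_\lambda\lambda^{-j}1_{B_\lambda(y)}$.

Test (3.5) against $\chi_L\nabla s$. By the assumption on $y$, the weight $\langle x\rangle^{-1}$ in the bound for $F$, which is centred at the vortex, satisfies $|\chi_L\nabla s|\langle x\rangle^{-1}\lesssim s^{-1}$. Thus
$$\int\chi_L\nabla^2s:\overline{(S(w)+S_1)}\le C\,\mathrm{Err}.$$
Since $\nabla^2s=s^{-3}(\rho^2\mathrm{Id}+x^\perp\otimes x^\perp)$ and $2|\nabla w|^2+\Lambda\ge|\partial w|^2$,
$$\nabla^2s:(S(w)+S_1)\ge\frac{\rho^2}{s^3}\big(|\partial w|^2+\operatorname{tr}S_1+D\big)+\frac{2|\partial_\theta w|^2+\mathcal C(x^\perp,x^\perp)}{s^3}+\frac{\Lambda-D}{s}.$$
The term containing $\operatorname{tr}S_1+D$ contributes $O(\mathrm{Err})$. With $\nu=\chi_L/s$, it remains to prove
$$\int\nu\,\overline{(\Lambda-D)}\ge-\frac12\int\chi_Ls^{-3}\overline{|\Theta^\perp|^2}-C\,\mathrm{Err}.\tag{4.2}$$

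Split $P$ and $Q$ as we split $w$, taking for $P^0$ the radial field given by the circular mean of the radial component. Both parts solve (3.4), and the left side of (4.2) is the sum of their contributions. Define
$$\zeta(t,r)=\frac1r\int_0^rn^0(t,r')\,r'dr',\qquad Y=|\zeta|+|\Theta^\perp|.$$
The Hardy and Wirtinger inequalities give
$$\|Y/r\|_{L^2(B_\lambda(y))}\lesssim\|\partial w\|_{L^2(B_\lambda(y))}.\tag{4.3}$$
Cauchy–Schwarz gives $|\zeta|\lesssim\delta$, and the Sobolev–Poincaré inequality gives $\|\Theta^\perp\|_{L^4(B_\lambda(y))}\lesssim\delta\lambda^{1/2}$. So $Y=O_2(s^{1/2})$. Use this bound against the part $gh\lesssim h^2$ of the sources, and use (4.3) against the part $k$. Since $|\nu'|\lesssim s^{-2}$, we get
$$\int|\nu'|\,\overline{Y(|P|+|Q|)}\lesssim\mathrm{Err}.\tag{4.4}$$

*The nonradial part.* By (3.7), its contribution is
$$\frac12\int\Delta\nu\,\overline{\big(|n^\perp|^2-|\Theta^\perp|^2\big)}-\int\nabla\nu\cdot\overline{\Theta^\perp P}-\Big[\int\nu n^\perp\Theta^\perp\Big].$$
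We have $\Delta(1/s)=s^{-3}-3\rho^2s^{-5}\le s^{-3}$. By (4.3) and (4.4), this contribution is at least the right side of (4.2).

*The radial part.* From (3.4), $\zeta_t=P^0\cdot e_r-\partial_r\Theta^0$. Also $\operatorname{div}(\nu\zeta e_r)=\nu n^0+\nu'\zeta$. Differentiating $\int\nu\zeta\,\partial_r\Theta^0$ in time shows that the radial contribution equals
$$-2\int\nu'\,\overline{\zeta n^0}+\int\nu'\,\overline{\zeta Q}-\int\overline{\big(\nu'n^0+\partial_r(\nu'\zeta)\big)\partial_rn^0}+\Big[\int\nu\zeta\,\partial_r\Theta^0\Big].$$
Since $\partial_r\zeta=n^0-\zeta/r$, the last three terms are $O(\mathrm{Err})$ by (4.3) and (4.4). The first equals
$$2\pi\int_0^\infty(\nu'/r)'\,r^2\,\overline{\zeta^2}\,dr.$$
For $r<L$, $(\nu'/r)'=(-s^{-3})'\ge0$. The region $L<r<2L$ contributes $O(I_y(4L))$ by (4.3). This proves (4.2). ∎

Fix $\gamma=1/200$. The crude bound (4.1) already gives an estimate with a small power loss.

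**Lemma 4.2.** *Let $R$ be large and $R/16\le|y|\le16R$. Let $L$ be dyadic with $R^{1/2}\le L\le R/128$. Then*
$$\overline{h^2}(y)\lesssim R^\gamma\mathcal M,\qquad\mathcal M=I_y(4L)+\int_{B_{4L}(y)}h_T^2+R^{-1/2}X.$$

*Proof.* On $B_{4L}(y)$ we have $k\lesssim(\delta+R^{-1})h+m/R$. Hence, for $\lambda\le4L$,
$$\sqrt{I_y(\lambda)\tilde I_y(\lambda)}\lesssim(\delta+\lambda^{-1/2})I_y(\lambda)+\lambda^{3/2}R^{-2}X.$$
For $\rho\le L/2$, (3.3) gives
$$I_y(\rho)\lesssim\int\chi_L\rho^2s^{-3}\overline{|\partial w|^2}+X/R,$$
because the contribution from outside $B_L(y)$ is exponentially small. Lemma 4.1 and (4.1) now yield
$$I_y(\rho)\le C\mathcal M+C\sum_{\rho\le\lambda\le4L}(\delta+\lambda^{-1/2})I_y(\lambda).$$
This is trivially true also for $L\le\rho\le4L$.

Put $\tau=1-2^{-\gamma}$. Choose an absolute dyadic $\rho_0$, and $\delta$ small, so that $C(\delta+\rho_0^{-1/2})\le\tau$. For $\rho\ge\rho_0$ let
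$$U(\rho)=C\mathcal M+\tau\sum_{\rho\le\lambda\le4L}I_y(\lambda).$$
Then $U(\rho)-U(2\rho)=\tau I_y(\rho)\le\tau U(\rho)$, so $U(\rho)\le2^\gamma U(2\rho)$. Since $U(8L)=C\mathcal M$, we conclude that $\overline{h^2}(y)\lesssim I_y(\rho_0)\lesssim R^\gamma\mathcal M$. ∎

## 5. A lemma on planar stress fields

For a symmetric matrix $S$, let $S^-=\max(0,-\lambda_{\min}(S))$. The point of the next lemma is that only the *truncated* negative part appears.

**Lemma 5.1.** *Let $K\ge1$. Let $S$ be a smooth symmetric matrix field on $\mathcal Q=[-2,2]^2$ with*
$$\int_{\mathcal Q}(|S|+|\operatorname{div}S|)\le1,\qquad\operatorname{tr}S\ge-K.$$
*Let $M$ be a smooth positive semidefinite matrix field supported in $\mathcal Q'=[-1,1]^2$, with $\|M\|_{C^2}\le1$. Then*
$$\int M:S\ge-C\Big(K^{-1/2}+\int_{\mathcal Q}|\operatorname{div}S|+\int_{\mathcal Q}\min(S^-,K)\Big).$$

*Proof.* We may assume that $K$ is large. Let $F=\operatorname{div}S$. Define a diagonal field $\Pi$ by
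$$\Pi_{11}(x)=\int_{-2}^2|F_1(\tau,x_2)|\,d\tau-\int_{-2}^{x_1}F_1(\tau,x_2)\,d\tau,$$
and symmetrically for $\Pi_{22}$. Then $\Pi\ge0$, $\|\Pi\|_{L^1}\lesssim\|F\|_{L^1}$, and $S+\Pi$ is continuous, symmetric and divergence free.

Thus $S+\Pi=\operatorname{cof}\nabla^2U$ for some $U\in C^2(\mathcal Q)$, the Airy stress function. The matrices $S+\Pi$ and $\nabla^2U$ have the same eigenvalues. After subtracting an affine function, $\|U\|_{L^\infty}\lesssim\|U\|_{W^{2,1}}\lesssim1$.

Consider the sup-convolution
$$U^K(x)=\max_{y\in\mathcal Q}\big(U(y)-\tfrac K2|x-y|^2\big).$$
For $x\in\mathcal Q'$, every maximizer lies within distance $\varrho=CK^{-1/2}$ of $x$, and so is an interior point. The scaled embedding $W^{2,1}\subset L^\infty$ gives
$$0\le U^K(x)-U(x)\le\operatorname*{osc}_{B_\varrho(x)}U\lesssim\int_{B_\varrho(x)}\big(|\nabla^2U|+\varrho^{-1}|\nabla U|\big).$$
Hence $\|U^K-U\|_{L^1(\mathcal Q')}\lesssim K^{-1/2}$.

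The function $U^K$ is semiconvex. By Alexandrov's theorem it is twice differentiable almost everywhere, and its distributional Hessian dominates its pointwise Hessian. Let $x\in\mathcal Q'$ be a point of twice differentiability, with maximizer $y$. Then
$$x=\Phi(y):=y-K^{-1}\nabla U(y),\qquad\nabla^2U(y)\le K\,\mathrm{Id},\qquad\nabla^2U^K(x)\ge\nabla^2U(y).$$
The last inequality follows from $U^K(x+v)-U^K(x)\ge U(y+v)-U(y)$.

On $\mathcal G=\{\nabla^2U\le K\,\mathrm{Id}\}$, the trace assumption places both eigenvalues of $\nabla^2U$ in $[-2K,K]$. On this set, therefore, $|\det\nabla\Phi|\le9$ and $(\nabla^2U)^-\le\min(S^-,2K)$. The area formula gives, for the pointwise Hessian,
$$\int_{\mathcal Q'}(\nabla^2U^K)^-\le\int_{\mathcal G}(\nabla^2U)^-|\det\nabla\Phi|\le18\int_{\mathcal Q}\min(S^-,K).$$
Finally,
$$\int M:S=\int U\operatorname{div}\operatorname{div}(\operatorname{cof}M)-\int M:\Pi.$$
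Replace $U$ by $U^K$, at cost $O(K^{-1/2})$, and use $\operatorname{cof}M\ge0$. ∎

## 6. The outer estimate

We now take $y=0$ and improve (4.1) to a bound that is summable over dyadic scales.

**Proposition 6.1.** *There are numbers $\mathcal E_R\ge0$ with $\sum_R\mathcal E_R\lesssim\delta^2$ such that, for all large dyadic $R$ and all $\rho\ge1$,*
$$\int\psi_R\,\mathcal T\ge-C\big(R^{-\gamma/2}X+\mathcal E_R\big).$$

*Proof.* Set
$$\mu=R^{3/4},\qquad\ell=R^{19/20},\qquad K=R^\gamma,\qquad\mathcal A=\{R/8\le|x|\le8R\}.$$
Let $A_\lambda$ denote convolution with the probability density $c\lambda^{-2}e^{-\langle x/\lambda\rangle}$. The $j$-th derivatives of this kernel are bounded by $C_j\lambda^{-j}$ times the kernel. Translation by $v$ changes it by a factor at most $e^{|v|/\lambda}$. In particular, for $F\ge0$,
$$A_\ell A_\mu F\lesssim A_\ell F,\qquad A_\mu(e^{-|\cdot|}*F)\lesssim A_\mu F.$$

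Write $\operatorname{Cov}(F,F')=A_\mu(FF')-A_\mu F\,A_\mu F'$ and $\operatorname{Var}F=A_\mu|F|^2-|A_\mu F|^2$. The Poincaré inequality for the log-concave density $ce^{-\langle x\rangle}$, and Cauchy–Schwarz, give
$$\operatorname{Var}\Theta\lesssim\mu^2A_\mu h^2,\qquad|A_\mu\partial w|\lesssim A_\mu h\lesssim\mu^{-1}.\tag{6.1}$$

Let $\mathcal H=A_\ell\overline{h^2}$, so that $\int_{\mathcal A}\mathcal H\lesssim RX$. On $\mathcal A$, the definition of $X$ and (2.3) give
$$\mathcal H\lesssim R^{1/10}\frac XR,\qquad A_\ell\overline{k^2}+\big(\mathcal H\,A_\ell\overline{k^2}\big)^{1/2}\lesssim R^{-7/20}\frac XR,\qquad\mu A_\ell h_T^2\lesssim R^{-3/20}\frac XR.\tag{6.2}$$
We write $\mathrm{Neg}$ for any quantity that is $O(R^{-1/10}X/R)$ pointwise on $\mathcal A$. For example, $(\mu/\ell)\mathcal H=\mathrm{Neg}$.

Put $\mathcal E_R=\int_{\mathcal A}A_\ell h_T^2$. The function $A_\ell1_{\mathcal A}$ is at most $1$, and is $O(e^{-cR^{1/20}})$ outside $\{R/16\le|x|\le16R\}$. Hence $\sum_R\mathcal E_R\lesssim\int h_T^2\lesssim\delta^2$.

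Let $W=(N,\Xi)=A_\mu w$. We will apply Lemma 5.1 to the smooth symmetric field
$$\Sigma=A_\ell\,\overline{\big(A_\mu S(w)-S(W)+A_\mu S_1\big)}.$$
It satisfies $\int_{\mathcal A}|\Sigma|\lesssim RX$.

*Step 1: the divergence.* The pair $W$ solves (3.4) with sources $A_\mu P$ and $A_\mu Q$. Therefore
$$\partial_t(2N\nabla\Xi)+\operatorname{div}S(W)=\nabla\Delta(N^2)+2(\operatorname{div}A_\mu P)\nabla\Xi+2N\nabla A_\mu Q.$$
By (6.1), the last two terms are $O(\mu^{-2}A_\mu h^2+\mu^{-1}A_\mu h\,A_\mu k)$. Subtract this identity from $A_\mu$ applied to (3.5), integrate in time, and apply $A_\ell$. On $\mathcal A$ we get
$$|\operatorname{div}\Sigma|\lesssim A_\ell h_T^2+\mu^{-2}\mathcal H+\mu^{-1}\big(\mathcal H\,A_\ell\overline{k^2}\big)^{1/2}+R^{-3}X.$$
The last term covers the exponentially small contribution of the force $F$ from $B_{R/16}$. By (6.2),
$$\int_{\mathcal A}|\operatorname{div}\Sigma|\lesssim\mathcal E_R+R^{-1/10}X.\tag{6.3}$$

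*Step 2: the isotropic part.* Apply $A_\mu$ to (3.7) and subtract the same identity for $W$:
$$\begin{aligned}A_\mu\Lambda(w)-\Lambda(W)={}&A_\mu D-(NA_\mu Q-A_\mu P\cdot\nabla\Xi)+\tfrac12\Delta(\operatorname{Var}n-\operatorname{Var}\Theta)\\&+\operatorname{div}\operatorname{Cov}(\Theta,P)-\partial_t\operatorname{Cov}(n,\Theta).\end{aligned}$$
Integrate in time and apply $A_\ell$. By (6.1), all terms on the right except the first are bounded by a constant times
$$\frac\mu\ell\mathcal H+\big(\mathcal H\,A_\ell\overline{k^2}\big)^{1/2}+\mu A_\ell h_T^2.$$
Hence
$$A_\ell\overline{\big(A_\mu\Lambda(w)-\Lambda(W)\big)}=A_\ell A_\mu\overline D+\mathrm{Neg},\tag{6.4}$$
$$\Sigma=2A_\ell\overline{\big(A_\mu(\nabla w\otimes\nabla w)-\nabla W\otimes\nabla W\big)}+A_\ell A_\mu\overline{\mathcal C}+\mathrm{Neg}.\tag{6.5}$$
The first term in (6.5) is an average of covariance matrices, so it is positive semidefinite. Thus
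$$\Sigma^-\le CA_\ell\overline{gh^2}+\mathrm{Neg}.\tag{6.6}$$

*Step 3: the trace.* We have
$$2\operatorname{Var}(\nabla w)+A_\mu\Lambda(w)-\Lambda(W)\ge\operatorname{Var}(\partial w).$$
So (6.4) and (6.5) imply
$$\operatorname{tr}\Sigma\ge A_\ell\overline{\operatorname{Var}(\partial w)}-CA_\ell A_\mu\overline{h^3}+\mathrm{Neg}.$$
Fix $(t,x)$ and let $\xi=A_\mu\partial w(t,x)$. By (3.3) and (6.1),
$$h^2\le C\big(e^{-|\cdot|}*|\partial w-\xi|^2+k^2\big)+C\mu^{-2}.$$
Where $h^2\ge2C\mu^{-2}$, absorb the last term and use $h\lesssim\delta$. Elsewhere, $h^3\lesssim h^2/\mu$. Averaging around $x$ gives
$$A_\mu h^3\lesssim\delta\operatorname{Var}(\partial w)+A_\mu k^2+\mu^{-1}A_\mu h^2.$$
For small $\delta$ it follows that
$$\operatorname{tr}\Sigma\ge-CR^{-1/10}X/R\quad\text{on }\mathcal A.\tag{6.7}$$

*Step 4: the truncated negative part.* Let $\mathcal H'=\mathcal H+\ell A_\ell h_T^2$ and
$$\mathcal A'=\{x\in\mathcal A:\mathcal H'(x)\le K^2X/R\}.$$
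Since $\int_{\mathcal A}\mathcal H'\lesssim RX$, we have $|\mathcal A\setminus\mathcal A'|\lesssim K^{-2}R^2$.

Suppose $x\in\mathcal A'$ and $|y-x|\le\ell\log K$. Then $\mathcal H'(y)\le K^3X/R$. Apply Lemma 4.2 with $\ell\le L<2\ell$. Since $\ell/R=K^{-10}$ and $X\le1$,
$$\overline{h^2}(y)\lesssim K\big(\ell\mathcal H'(y)+R^{-1/2}X\big)\lesssim K^{-6}.$$
Also $\overline{k^2}(y)\lesssim\overline{h^2}(y)+R^{-2}$. Lemma 3.2 gives $g(t,y)\lesssim K^{-1}$ for $|t|\le T$.

The part of the kernel of $A_\ell$ with $|v|>\ell\log K$ contributes to $\int_{\mathcal A}A_\ell\overline{gh^2}$ at most
$$CX\int_{|v|>\ell\log K}\ell^{-2}e^{-|v|/\ell}(R+|v|)\,dv\lesssim K^{-1/2}RX.$$
Using (6.6) on $\mathcal A'$, and the measure bound on its complement, we conclude that
$$\int_{\mathcal A}\min(\Sigma^-,KX/R)\lesssim K^{-1/2}RX.\tag{6.8}$$

*Step 5: conclusion.* Let $M=\psi_Rs^{-3}x^\perp\otimes x^\perp$. Then $M\ge0$ and $|\nabla^jM|\lesssim R^{-1-j}$, uniformly in $\rho$.

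Rescale $\Sigma$ to $R\Sigma(R\,\cdot)/(C_1X)$, with $C_1$ a large constant. Use a fixed partition of unity to cover the rescaled support of $M$ by small squares whose doubles lie in $R^{-1}\mathcal A$. Lemma 5.1, with (6.3), (6.7) and (6.8), gives
$$\int M:\Sigma\ge-C\big(K^{-1/2}X+\mathcal E_R\big).$$

Insert (6.5) and move the convolutions onto $M$. Since
$$|A_\ell M-M|+|A_\mu A_\ell M-M|\lesssim\ell R^{-2}\langle x/R\rangle^{-3},$$
removing them costs $O(\ell X/R)$. We obtain
$$\int\psi_R\mathcal T\ge\int\psi_Rs^{-3}\,\overline{\big(2|\partial_\theta\Xi|^2-\tfrac12|\Theta^\perp|^2\big)}-C\big(K^{-1/2}X+\mathcal E_R\big).$$
On each circle, Wirtinger's inequality gives
$$\frac12\int|\Theta^\perp|^2\le\int|\partial_\theta\Xi|^2+\int|\Theta-\Xi|^2.$$
Finally, writing differences of $\Theta$ as integrals of $\nabla\Theta$ gives $\int_{B_{2R}}\overline{|\Theta-A_\mu\Theta|^2}\lesssim\mu^2RX$. The resulting error is $O(\mu^2R^{-2}X)$, which proves the proposition. ∎

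**Corollary 6.2 (outer estimate).** *For every $\rho\ge1$,*
$$I_0(\rho)\lesssim\delta^2+\big(\rho^{-1/4}+\delta^{\gamma/2}\big)X.\tag{6.9}$$

*Proof.* We may assume that $\rho$ is dyadic. Let $L\to\infty$ in Lemma 4.1. For fixed $T$, $I_0(4L)\to0$. By (2.3),
$$\limsup_{L\to\infty}\mathrm{Err}\lesssim\delta^2+(\rho^{-1/4}+\delta)X.$$
Choose a dyadic $R_*\sim1/\delta$ and write $\chi_L=\chi_{R_*}+\sum_{R_*<R\le L}\psi_R$. Apply (4.1) to the first term and Proposition 6.1 to the others:
$$\int\chi_L\mathcal T\ge-C\delta^2-C\big(\delta\log R_*+\rho^{-1/4}+R_*^{-\gamma/2}\big)X.$$
By (3.3), $I_0(\rho)\lesssim\int\rho^2s^{-3}\overline{|\partial w|^2}+X/\rho$, and (6.9) follows. ∎

## 7. A Liouville theorem for the linearized equation

Define the linearized energy density
$$\mathfrak e(v)=|\nabla(\kappa v)|^2+|\operatorname{Re}(\kappa v)|^2+1_{B_2}(|v|^2+|\nabla v|^2).$$
Since $\kappa v$ vanishes on $B_1$, Cauchy–Schwarz along rays gives, for $R\ge2$,
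$$\int_{B_R}\Big(|\nabla v|^2+\frac{|v|^2}{\langle x\rangle^2}\Big)\lesssim\log^2R\,\Big(\int_{B_R}|\nabla(\kappa v)|^2+\|v\|_{H^1(B_2)}^2\Big).\tag{7.1}$$

Regard functions as $\mathbb R^2$-valued, and write $J$ for multiplication by $i$. Complexify using a new imaginary unit $\iota$, and extend $\mathfrak e$ as a Hermitian form.

**Proposition 7.1.** *Let $\omega\in\mathbb R$. Suppose that $v\in H^1_{\rm loc}$ satisfies*
$$\iota\omega v+J\mathcal Lv\in\mathcal Z_{\mathbb C},\qquad\int\langle x\rangle^{-1}\mathfrak e(v)<\infty.$$
*Then $v\in\mathcal Z_{\mathbb C}$. In particular, $J\mathcal L$ has no $L^2$ eigenfunction with purely imaginary eigenvalue.*

*Proof.* Elements of $\mathcal Z$ are annihilated by $\mathcal L$ and have $\mathfrak e\in L^1$. No nonzero one lies in $L^2$, so the last assertion follows from the first.

By elliptic regularity, $v$ is smooth. Write $v=v_1V+v_2JV$ and $\mathcal D=-f^{-2}\operatorname{div}(f^2\nabla\,\cdot)$. Then
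$$\mathcal Lv=\big(\mathcal Dv_1+2f^2v_1+2r^{-2}\partial_\theta v_2\big)V+\big(\mathcal Dv_2-2r^{-2}\partial_\theta v_1\big)JV.\tag{7.2}$$

*Reduction to a homogeneous equation.* If $\omega\ne0$, subtract an element of $\mathcal Z_{\mathbb C}$ from $v$. If $\omega=0$, we may take $v$ real, and the equation reads
$$\mathcal Lv=c_0V-J\,c\cdot\nabla V.$$
Pair it with $\chi_R\partial_lV$. Since $\mathcal L\partial_lV=0$, the left side is $O(R^{-3}\int_{B_{2R}}|v|)$, which is $O(R^{-1/2}\log R)$ by (7.1). The $c_0$ term vanishes by parity. Since $\int\langle J\partial_1V,\partial_2V\rangle=\pi$, we get $c=0$.

Next pair with $\psi_RV$. By (7.2), $|c_0|R^2\lesssim R^{3/2}$, so $c_0=0$. In all cases we may thus assume $\iota\omega v+J\mathcal Lv=0$.

*Separation of variables.* Let $p(r)$ and $q(r)$ be the coefficients of $e^{\iota j\theta}$ in $v_1$ and $\iota v_2$. With $\sigma=rf^2$ and $\Omega=\omega+2j/r^2$,
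$$\frac{(\sigma p')'}\sigma=\Big(\frac{j^2}{r^2}+2f^2\Big)p+\Omega q,\qquad\frac{(\sigma q')'}\sigma=\frac{j^2}{r^2}q+\Omega p.\tag{7.3}$$
The functions $fp$ and $fq$ are $C^1$ up to $r=0$, so $\sigma p'$ and $\sigma q'$ tend to $0$ there. Also
$$\int_2^\infty\big(p^2+p'^2+q'^2+j^2q^2/r^2\big)dr<\infty.\tag{7.4}$$
Here we have taken $p,q$ real, as we may. The symmetry $(\omega,j,q)\mapsto(-\omega,-j,-q)$ lets us assume $\omega\ge0$.

*A monotone quantity.* As in [dPFK], we divide by the translation mode. The positive pair $(p_0,q_0)=(f'/f,1/r)$ solves (7.3) with $\omega=0$ and $j=-1$. For $j\ne0$ put
$$\alpha=p/p_0,\quad\beta=q/q_0,\quad W_1=\sigma p_0^2\alpha',\quad W_2=\sigma q_0^2\beta',\quad\mathcal W=\alpha W_1+\beta W_2.$$
Then $\mathcal W(0+)=0$, and
$$\begin{aligned}W_1'/\sigma&=(j^2-1)r^{-2}p_0p+p_0q_0(\Omega\beta+2r^{-2}\alpha),\\ W_2'/\sigma&=(j^2-1)r^{-2}q_0q+p_0q_0(\Omega\alpha+2r^{-2}\beta).\end{aligned}\tag{7.5}$$
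Therefore $\mathcal W'=\sigma(p_0^2\alpha'^2+q_0^2\beta'^2+\mathcal B)$, where
$$\mathcal B=\frac{j^2-1}{r^2}(p^2+q^2)+\frac2{r^2}p_0q_0(\alpha^2+\beta^2)+2\Omega pq.$$
Since $p_0q_0(\alpha^2+\beta^2)\ge2|pq|$,
$$\mathcal B\ge\frac{(|j|-1)^2}{r^2}(p^2+q^2)\qquad\text{wherever }|\Omega|\le2|j|/r^2.\tag{7.6}$$

*The case $\omega>0$.* The vector $Y=\sqrt\sigma\,(p,q)$ solves
$$Y''=\left(\begin{pmatrix}2&\omega\\ \omega&0\end{pmatrix}+O(r^{-2})\right)Y.$$
The constant matrix has eigenvalues $\nu_\pm=1\pm\sqrt{1+\omega^2}$ and eigenvectors $(\nu_\pm,\omega)$. The associated first-order system has four distinct characteristic roots and an integrable perturbation. By Levinson's theorem [CL, Chapter 3, Theorem 8.1], it has a basis of solutions asymptotic to those of the constant system. One grows exponentially, two oscillate, and one decays exponentially.

By (7.4), $\int^\infty Y_1^2\,dr/r<\infty$, which leaves only the decaying solution. Suppose $(p,q)\ne0$. After a change of sign, $p,q>0$ for large $r$, and both decay exponentially with their derivatives.

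Let $r_*=0$ if $j\ge0$, and $r_*=(2|j|/\omega)^{1/2}$ if $j<0$. Then $\Omega>0$ on $(r_*,\infty)$. On any interval $(r_1,\infty)\subset(r_*,\infty)$ where $p,q>0$, (7.3) shows that $\sigma p'$ and $\sigma q'$ increase to $0$. So $p$ and $q$ are decreasing there and cannot vanish at $r_1$. Positivity therefore persists down to $r_*$.

If $j\ge0$, then $\sigma p'$ is negative and increasing on $(0,\infty)$. This contradicts $\sigma p'(0+)=0$.

If $j<0$, (7.5) shows that $W_1$ and $W_2$ increase strictly to $0$ on $(r_*,\infty)$. Hence $\mathcal W(r_*)<0$. But (7.6) applies on $(0,r_*)$ and gives $\mathcal W(r_*)\ge0$, again a contradiction. So $v=0$.

*The case $\omega=0$, $j\ne0$.* By (7.6), $\mathcal W$ is nondecreasing on $(0,\infty)$. Put
$$\mathsf E=p^2+p'^2+q'^2+q^2/r^2,\qquad\mathcal W_0=\sigma(pp'+qq').$$
For large $r$, (7.3) gives
$$\mathcal W_0'\ge\tfrac34\sigma\mathsf E\ge\tfrac3{2r}|\mathcal W_0|.$$
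If $\mathcal W_0$ were positive at some large $r$, it would grow at least like $r^{3/2}$. This is impossible, since (7.4) gives $\int^\infty r^{-2}|\mathcal W_0|\,dr<\infty$. Hence $\mathcal W_0\le0$ for large $r$, and so $\int^\infty r\mathsf E\,dr<\infty$.

Since $|\mathcal W|\lesssim r^2\mathsf E$ for large $r$, it follows that $\mathcal W$ tends to $0$ along a sequence. Thus $\mathcal W\equiv0$. For $|j|\ge2$, (7.6) gives $p=q=0$. For $|j|=1$, $\alpha$ and $\beta$ are constants with $\alpha+j\beta=0$, which gives the translation modes.

*The case $\omega=0$, $j=0$.* Here $\sigma q'=0$, so $q$ is constant, which gives the phase mode. Also $\sigma p'=O(r^3)$ at $0$ by (7.3), so $\sigma pp'$ vanishes at $0$. It is nondecreasing by (7.3). Therefore $p^2$ is nondecreasing, and (7.4) forces $p=0$. ∎

## 8. The inner estimate and the proof of Theorem 1

**Lemma 8.1.** *Given $R\ge2$ and $\tau>0$, there are $R_1\ge R$ and $C_1$ with the following property. Let $\omega\in\mathbb R$, and let $v\in H^1(B_{R_1})$ satisfy (1.1) and $\iota\omega v+J\mathcal Lv=Z+F$, with $Z\in\mathcal Z_{\mathbb C}$. Then*
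$$\|v\|_{L^2(B_R)}^2\le\tau\int_{B_{R_1}}\langle x\rangle^{-1}\mathfrak e(v)+C_1\langle\omega\rangle^{-2}\|F\|_{L^2(B_{R_1})}^2.$$

*Proof.* Otherwise there are $v_l,\omega_l,Z_l,F_l$, defined on $B_l$ with $l\to\infty$, such that
$$\|v_l\|_{L^2(B_R)}=1,\qquad\int_{B_l}\langle x\rangle^{-1}\mathfrak e(v_l)\le1/\tau,\qquad\|F_l\|_{L^2(B_l)}=o(\langle\omega_l\rangle).$$
By (7.1), a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to some $v\ne0$ satisfying (1.1).

Testing the equation against $\chi\mathcal Z$ removes the term $\iota\omega_lv_l$. It shows that the coefficients of $Z_l$ are $O_\tau(1+\|F_l\|_{L^2})$.

If $|\omega_l|\to\infty$, divide the equation by $\omega_l$ and pass to the limit. This gives $v=0$, a contradiction. Otherwise, along a subsequence, the limit satisfies the hypotheses of Proposition 7.1. Then $v\in\mathcal Z_{\mathbb C}$, and (1.1) again gives $v=0$. ∎

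**Proposition 8.2 (inner estimate).** *Given $R\ge2$ and $\tau>0$, if $\delta$ is small enough in terms of $R$ and $\tau$, then*
$$\overline{\|\varepsilon\|_{H^1(B_R)}^2}\le\tau X+C_{R,\tau}\delta^2.$$

*Proof.* By (7.1), $\overline{\|\varepsilon\|^2_{H^1(B_{R'})}}\le C_{R'}X$ for every $R'$.

*The $L^2$ norm.* Let $v_\omega=\int_{-T}^Te^{-\iota\omega t}\varepsilon\,dt$. By (2.1), Lemma 8.1 applies to $v_\omega$ with
$$F=-J\int_{-T}^Te^{-\iota\omega t}\mathcal N\,dt-[e^{-\iota\omega t}\varepsilon].$$
Use the lemma with a parameter $\tau'$ and integrate in $\omega$. Plancherel's theorem, (2.2) and the integrability of $\langle\omega\rangle^{-2}$ give
$$\overline{\|\varepsilon\|_{L^2(B_R)}^2}\le\tau'\int_{B_{R_1}}\langle x\rangle^{-1}\overline{\mathfrak e(\varepsilon)}+C_{R,\tau'}\delta^2.$$
Since $\eta=2\operatorname{Re}(\kappa\varepsilon)+|\kappa\varepsilon|^2$, we have $\mathfrak e(\varepsilon)\lesssim\mathsf e+|\varepsilon|^4$. Summing (6.9) over dyadic $\rho\le2R_1$ gives
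$$\int_{B_{R_1}}\langle x\rangle^{-1}\overline{\mathfrak e(\varepsilon)}\le C\big(1+\delta^{\gamma/2}\log R_1\big)X+C_{R_1}\delta^2.$$
Here $C$ is independent of $R_1$, because of the gain $\rho^{-1/4}$ in (6.9). Choose $\tau'$ small, and then $\delta$ small. This proves the proposition with $L^2$ in place of $H^1$.

*The gradient.* Let $R'\ge R$. By (2.1) and (2.2), $i\varepsilon_t+\Delta\varepsilon=\mathcal F$ with
$$\|\mathcal F\|_{L^2(B_{2R'})}\le C_{R'}\big(\|\varepsilon\|_{L^2(B_{2R'})}+\delta\|\varepsilon\|_{H^1(B_{2R'})}\big).$$
For $\mathbf a=\chi_{R'}\nabla\langle x\rangle$, the usual virial identity reads
$$\frac d{dt}\int\mathbf a\cdot\langle i\varepsilon,\nabla\varepsilon\rangle=2\int\partial_j\mathbf a_l\langle\partial_j\varepsilon,\partial_l\varepsilon\rangle-\frac12\int|\varepsilon|^2\Delta\operatorname{div}\mathbf a+\int\langle\mathcal F,2\mathbf a\cdot\nabla\varepsilon+\varepsilon\operatorname{div}\mathbf a\rangle.$$
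We have $\nabla^2\langle x\rangle\ge\langle x\rangle^{-3}\mathrm{Id}$. The derivative of the cutoff contributes $O\big(R'^{-1}\int_{B_{2R'}}|\nabla\varepsilon|^2\big)$ to the first term. Integrating in time and using (7.1), we find
$$R^{-3}\int_{B_R}\overline{|\nabla\varepsilon|^2}\le C\log^2R'\;I_0(2R')+C_{R'}\Big(\delta^2+\delta X+X^{1/2}\big(\overline{\|\varepsilon\|^2_{L^2(B_{2R'})}}\big)^{1/2}\Big).$$
Insert (6.9). First choose $R'$ so that $R^3R'^{-1/4}\log^2R'$ is small compared with $\tau$. Then apply the $L^2$ estimate on $B_{2R'}$ with a sufficiently small parameter. Finally take $\delta$ small and use Young's inequality. ∎

**Proof of Theorem 1.** By (6.9), there is an absolute $R_0$ such that, for small $\delta$,
$$I_0(\rho)\le C\delta^2+\tfrac12X\qquad(\rho\ge R_0).$$
For $1\le\rho\le R_0$ and $R\ge2R_0$, the definition of $h$ gives
$$I_0(\rho)\le\int_{B_{R_0}}\overline{h^2}\le C_R\overline{\|\varepsilon\|_{H^1(B_R)}^2}+Ce^{-R/4}X.$$
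Fix $R$ large and apply Proposition 8.2. We obtain the same bound $C\delta^2+\frac12X$ in this range.

Hence $X\le1$ implies $X\le C\delta^2$, with $C$ independent of $T$. By continuity, $X\le C\delta^2$ for all $T$. Letting $T\to\infty$,
$$\sup_{R\ge1}\frac1R\int_{\mathbb R}\int_{B_R}h^2\,dx\,dt\lesssim\delta^2.\tag{8.1}$$
With (2.2), this gives both estimates in the theorem.

For each $R$, the function $t\mapsto\int\chi_R^2|\varepsilon|^2$ is integrable, by (7.1) and (8.1). It is also Lipschitz, since $\varepsilon$ is bounded in $H^1_{\rm loc}$ and $\varepsilon_t$ is bounded in $H^{-1}_{\rm loc}$. It therefore tends to $0$ as $t\to\pm\infty$.

Interpolation gives $\varepsilon(t)\to0$ in $H^s_{\rm loc}$ for $s<1$. Boundedness in $H$ gives weak convergence in $H$. Finally, (2.2) gives $\dot a,\dot\varphi\to0$. ∎

## 9. Proof of Theorem 2

Fix a small $\delta>0$. Using a logarithmic cutoff, choose a smooth real $\phi_0$ that vanishes near $0$, equals $\pi$ outside a compact set, and satisfies $\|\nabla\phi_0\|_{L^2}\le\delta/2$. For large dyadic $\lambda$ let
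$$\Psi_0=Ve^{i\phi_0(x/\lambda)}.$$
As $\lambda\to\infty$, $d_E(\Psi_0,V)\to\|\nabla\phi_0\|_{L^2}$, so Theorem 1 applies.

Since $\Psi_0=V$ on $B_3$, local uniqueness of the parameters solving (1.1) gives $a(0)=0$, and we may take $\varphi(0)=0$. Thus $u(0)=e^{i\phi_0(x/\lambda)}$. Normalize the lifting in Lemma 3.1 by $\phi(0,0)=0$. Since $u=e^{i\varphi}$ on $B_1$, we have $\phi(t,0)=\varphi(t)$ for all $t$.

Put $\Theta^\lambda(t,x)=\Theta(\lambda t,\lambda x)$ and $n^\lambda(t,x)=\lambda n(\lambda t,\lambda x)$. Then $n^\lambda$ and $\nabla\Theta^\lambda$ are bounded in $L^\infty_tL^2_x$. The initial values of $(n^\lambda,\Theta^\lambda)$ tend locally to $(0,\phi_0)$.

By (2.3) and (3.4), the rescaled sources $\lambda(P,Q)(\lambda t,\lambda x)$ are $O(\lambda^{-1/2}\log\lambda)$ in $L^1_{\rm loc}$. The second equation of (3.4) bounds the local means of $\Theta^\lambda$ on bounded time intervals. Hence $\Theta^\lambda$ converges weakly in $L^2_{\rm loc}$ to the solution of
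$$\Theta^\infty_{tt}=2\Delta\Theta^\infty,\qquad(\Theta^\infty,\Theta^\infty_t)|_{t=0}=(\phi_0,0).$$
The function $\Theta^\infty-\pi$ has smooth compactly supported data, so it tends uniformly to $0$. Fix $t_0>0$ with $\Theta^\infty\ge3$ for $t\ge t_0$.

Let $\Theta_{(R)}(t)$ be the mean of $\Theta(t)$ over $B_R$. Poincaré's inequality and (8.1) give
$$\|\Theta_{(2R)}-\Theta_{(R)}\|_{L^2(\mathbb R)}\lesssim\delta\sqrt R,\qquad\text{hence}\qquad\|\Theta_{(\lambda)}-\Theta_{(1)}\|_{L^2(\mathbb R)}\lesssim\delta\sqrt\lambda.$$
Also $\Theta_{(1)}=\varphi+O(\delta)$. So the mean of $\varphi$ over $[\lambda t_0,\lambda(t_0+1)]$ is at least $3-C\delta-o(1)$.

For large $\lambda$, therefore, $\varphi(t)=\pi/2$ at some time $t$. The last assertion of Theorem A then bounds $\|\Psi(t)-V\|_H$ from below by an absolute constant. ∎
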